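\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[subsection]{Example}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\sA}{\mathcal A}
\newcommand{\sC}{\mathcal C}
\newcommand{\sO}{\mathcal O}
\newcommand{\sY}{\mathcal Y}
\DeclareMathOperator{\oH}{H}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Griff}{Griff}
\DeclareMathOperator{\Sym}{Sym}
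\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\pr}{pr}

\title[On the Griffiths group of O'Grady's symplectic varieties]{On the Griffiths group of O'Grady's ten-dimensional symplectic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Griffiths group of a projective symplectic manifold of type OG10, or of type $\mathrm{K3}^{[n]}$ with $n\geq6$, can have infinite rank, although all its intermediate jacobians vanish. We give a sufficient condition in terms of the period. It holds on a dense subset of every moduli space of polarised manifolds of these types, and for the Li--Pertusi--Zhao and Laza--Sacc\`a--Voisin varieties of a dense set of cubic fourfolds.
\end{abstract}

\keywords{Griffiths group, Ceresa cycle, Picard modular surfaces, cubic fourfolds, irreducible holomorphic symplectic manifolds}

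\maketitle

\tableofcontents

\section*{Introduction}

An irreducible holomorphic symplectic manifold of type OG10 is determined up to birational equivalence by its period (\cite{Ono}). The period is known for the standard examples. Perego and Rapagnetta computed it for the desingularised moduli spaces $\widetilde M_v(S,H)$ of sheaves on a K3 surface (\cite{PR}). Giovenzana, Giovenzana and Onorati computed it for the \emph{LPZ varieties} $\widetilde M_\lambda(V,\tau)$, which Li, Pertusi and Zhao attach to the Kuznetsov component of a cubic fourfold $V$, and used it to compare them with the \emph{LSV varieties} $\operatorname{IJ}(V)$ (\cite{GGO,LPZ,LSV}).

Birational symplectic manifolds have isomorphic Chow rings (\cite{Rie}), so the period also governs the algebraic cycles. This paper is about the Griffiths group $\Griff^p(X)$ of homologically trivial cycles of codimension $p$ modulo algebraic equivalence. The classical way to detect its elements is the Abel--Jacobi map. Manifolds of type $\mathrm{K3}^{[n]}$ and OG10 have no rational cohomology in odd degree (see \cite{dCRS} for OG10), so their Abel--Jacobi maps are zero. One is led to the following question.

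\begin{center}
\underline{{\bf Q}}: Do homological and algebraic equivalence agree on these manifolds, up to torsion?
\end{center}

The answer is negative. In Theorem~\ref{thm:main} we give a condition on the period under which $\Griff^6(X)$ has infinite rank if $X$ is of type OG10, and $\Griff^7(X)$ has infinite rank if $X$ is of type $\mathrm{K3}^{[n]}$ with $n\geq 6$. It has the following consequence:

\begin{center}
\emph{In every moduli space of polarised manifolds of type OG10, or of type $\mathrm{K3}^{[n]}$ with $n\geq6$,\\ the manifolds whose Griffiths group has infinite rank are dense.}
\end{center}

The same is true for LPZ and LSV varieties over the moduli space of cubic fourfolds. See Corollary~\ref{cor:dense} for both statements and Example~\ref{ex:explicit} for explicit equations. To our knowledge, no element of infinite order was known in the Griffiths group of a manifold of type $\mathrm{K3}^{[n]}$ or OG10.

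Griffiths groups of infinite rank are known for very general abelian threefolds (\cite{Nori89}) and for very general non-rigid Calabi--Yau threefolds (\cite{Voi00}), where the Abel--Jacobi map detects them. The first non-torsion classes invisible to that map were found by Nori on complete intersections of large degree (\cite{Nori93}); see also \cite{AC}, and \cite{Fak} for generic jacobians of large genus. Exterior products of homologically trivial cycles were studied, modulo rational equivalence, by Rosenschon and Saito (\cite{RS}).

Our cycles come from exterior products $c\times\gamma$. Here $\gamma$ is a cycle on the cube of the elliptic curve $E\colon y^2=x^3-x$, arising from the Fermat quartic as in the work of Bloch (\cite{Blo}). The cycle $c$ is a Ceresa cycle on an abelian threefold $A$ that moves over a Picard modular surface. The relevant part of $\oH^6(A\times E^3)$ occurs in the cohomology of OG10, in the complement of the subring generated by $\oH^2$. We explain this in Section~\ref{sec:periods}, and we construct $\gamma$ and infinitely many cycles $c$ in Section~\ref{sec:ceresa}. The main difficulty is then the following.

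\begin{center}
\underline{{\bf Q}}: Why is $c\times\gamma$ not algebraically trivial?
\end{center}

Higher Abel--Jacobi invariants do not vanish on algebraically trivial cycles in general. In Section~\ref{sec:invariant} we show that one particular $\ell$-adic invariant does vanish on them, because a Koszul complex on the two-dimensional ball is exact. The same exactness, read through Hodge--Tate weights, shows that this invariant separates the cycles $c\times\gamma$.

Our examples form countably many two-dimensional families. We do not decide the first question for the very general member of a moduli space, nor for type $\mathrm{K3}^{[n]}$ with $2\leq n\leq5$.

From now on, Chow groups and Griffiths groups have rational coefficients.

\section{Periods and motives}\label{sec:periods}

\subsection{Periods of Picard type}\label{ss:picard}
Put $K=\Q(i)\subset\C$. A \emph{$K$-Hodge structure} of weight $w$ is a finite-dimensional $K$-vector space $L$ with a decomposition
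\[
L_\C:=L\otimes_K\C=\bigoplus_{p+q=w}L^{p,q}.
\]
We write $\overline L$ for its conjugate, and we take tensor operations over $K$. The underlying $\Q$-vector space $L_\Q$ is a rational Hodge structure, with complexification $L_\C\oplus\overline L_\C$. A one-dimensional $K$-Hodge structure is determined by its type. Let $\chi$ be the one of type $(1,0)$, so that $\chi_\Q=\oH^1(E,\Q)$ and $\chi\otimes\overline\chi=K(-1)$.

A polarised rational Hodge structure $T$ of weight $2$ is \emph{of Picard type} if it has dimension $6$ and $h^{2,0}=1$, and if $K$ acts on it by Hodge endomorphisms, with $z$ adjoint to $\bar z$. After conjugating the action if necessary, $T$ is a $K$-Hodge structure with $h^{2,0}=1$ and $h^{1,1}=2$. Then
\[
W=T\otimes\chi^{-1}
\]
has $h^{1,0}=1$ and $h^{0,1}=2$. Hence $W_\Q=\oH^1(A,\Q)$ for an abelian threefold $A$, defined up to isogeny. This is van Geemen's half twist (\cite{vG}). The induced polarisation identifies $\overline W$ with $W^\vee(-1)$.

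The polarised $K$-Hodge structures with these Hodge numbers on the vector space $W$ are parametrised by a two-dimensional ball $\mathbb B$. Its quotient by a neat congruence subgroup is a Picard modular surface $B$. It carries a polarised abelian scheme $\sA\to B$ with an action of an order of $K$, and all of this is defined over $\Qbar$. The threefold $A$ is isogenous to a fibre $\sA_b$. We say that $T$ is \emph{generic} if $b$ lies on no curve of $B$ defined over $\Qbar$. This excludes countably many curves.

The primitive cohomology of $A$ splits as
\begin{equation}\label{eq:prim}
\oH^3(A,\Q)_{\mathrm{prim}}=P_\Q\oplus(\textstyle\bigwedge^3W)_\Q,
\end{equation}
where $P$ is the primitive part of $W\otimes\bigwedge^2\overline W$. Since $\bigwedge^3\overline W$ has type $(2,1)$, we have $\bigwedge^2\overline W\cong W\otimes\chi$ and $P\cong\Sym^2W\otimes\chi$. Let $N=(\chi^3)_\Q\subset\oH^3(E^3,\Q)$ be the part of type $(3,0)+(0,3)$. We define
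\[
Y=A\times E^3\qquad\text{and}\qquad M=P\otimes\overline\chi^{\,3}.
\]
The non-zero Hodge numbers of $M$ are
\begin{equation}\label{eq:numbers}
h^{3,3}=1,\qquad h^{2,4}=2,\qquad h^{1,5}=3.
\end{equation}
From $\bigwedge^2\overline T\cong W\otimes\chi\otimes\overline\chi^{\,2}$ we get
\begin{equation}\label{eq:22}
\Sym^2\textstyle\bigwedge^2\overline T\cong M(-1).
\end{equation}

The space $M_\Q\subset P_\Q\otimes N$ is a direct summand of $\oH^6(Y,\Q)$. It is cut out by first taking a pair of conjugate eigenspaces for the action of $K^*\times K^*$ on $A\times E^3$, and then taking the kernel of the cup product with the polarisation of $A$. We write $\pr_M$ for the projector given by the eigenspace and Lefschetz decompositions. These constructions make sense over $B$, and we use the same letters for the resulting variations of Hodge structure.

\subsection{Symplectic manifolds}
We denote by $T(X)$ the transcendental lattice of $X$ and by $U$ the hyperbolic plane. We use the following known results.

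\begin{theorem}[\cite{Bul,FFZ}]\label{thm:FFZ}
Let $S$ be a projective K3 surface. Let $X$ be a smooth projective moduli space of stable sheaves on $S$, or a desingularised moduli space $\widetilde M_v(S,H)$ of type OG10. Then the motive of $X$ is a direct summand of a sum of Tate twists of motives of powers of $S$.
\end{theorem}

\begin{theorem}[\cite{Flo}]\label{thm:Flo}
\begin{enumerate}
\item Let $S$ be a projective K3 surface such that $T(S)_\Q$ embeds isometrically in $(U^{\oplus3}\oplus\langle-m\rangle)_\Q$ for some $m>0$. Then the Kuga--Satake correspondence of $S$ is algebraic.
\item The Hodge conjecture holds for all powers of every abelian fourfold of Weil type with discriminant $1$.
\end{enumerate}
\end{theorem}

We consider the following property of a projective irreducible holomorphic symplectic manifold $X$ and an integer $p$:
\begin{itemize}
\item[$(*)$] $T=T(X)_\Q$ is of Picard type, and one of the following holds:
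\begin{itemize}
\item $X$ is of type OG10, the discriminant of $T(X)$ is prime to $3$, and $p=6$;
\item $X$ is of type $\mathrm{K3}^{[n]}$ with $n\geq6$, and $p=7$.
\end{itemize}
\end{itemize}

\begin{lemma}\label{lem:occurs}
If $(*)$ holds, then the Hodge structure $M_\Q(4-p)$ is a direct summand of $\oH^{2p-2}(X,\Q)$.
\end{lemma}

\begin{proof}
The Lie algebra $\mathfrak{so}(\oH^2(X,\Q))$ acts on each $\oH^k(X,\Q)$, and the Hodge decomposition of $\oH^k$ is induced through this action by that of $\oH^2$ (see \cite[Section~2]{GKLR}). The operator defining the Hodge decomposition of $\oH^2$ lies in the unitary Lie algebra $\mathfrak u(T)\otimes\R$. The rational $\mathfrak u(T)$-module $(\Sym^2\bigwedge^2\overline T)_\Q$ is irreducible. So by (\ref{eq:22}) it is enough to find the $\mathfrak{gl}(I)$-module $\Sym^2\bigwedge^2I$ in $\oH^{2p-2}(X,\C)$, where $I=\overline T_\C$ is an isotropic subspace of dimension $3$ in $\oH^2(X,\C)$.

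For type OG10, the Looijenga--Lunts--Verbitsky decomposition is $\oH^*(X)=V_{(5)}\oplus V_{(2,2)}$ (\cite{GKLR}). The module $V_{(2,2)}$ is spanned by the squares $(e\wedge f)^2$, where $e$ and $f$ span an isotropic plane in $\oH^2(X,\C)\oplus U_\C$. The squares with $e,f\in I$ lie in the middle degree, which is $10$, and they span $\Sym^2\bigwedge^2I$.

For type $\mathrm{K3}^{[n]}$, the module structure is invariant under deformation, and all pairs of dual isotropic subspaces of dimension $3$ are conjugate under the special orthogonal group. We may therefore assume that $X$ is the Hilbert scheme of a K3 surface $S'$ and that $T\otimes_\Q\C\subset\oH^2(S',\C)$. The G\"ottsche--Soergel decomposition is equivariant for $\mathfrak{so}(\oH^2(S'))$ (see \cite[Section~3]{GKLR}). As $n\geq6$, the partition $(2,2,1^{n-4})$ contributes $\Sym^2\oH^2(S')\otimes\Sym^2\oH^2(S')$ to $\oH^{12}$. Finally, $\Sym^2I\otimes\Sym^2I$ contains $\Sym^2\bigwedge^2I$.
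\end{proof}

\begin{proposition}\label{prop:corr}
If $(*)$ holds, then there are algebraic correspondences
\[
\alpha\colon\CH^4(Y)\longrightarrow\CH^p(X)\qquad\text{and}\qquad\beta\colon\CH^p(X)\longrightarrow\CH^4(Y)
\]
such that $\beta\circ\alpha$ acts on $\oH^6(Y,\Q)$ as $\pr_M$.
\end{proposition}

\begin{proof}
We first show that $X$ is birational to one of the varieties of Theorem~\ref{thm:FFZ}, for a K3 surface $S$ with $T(S)\cong T(X)$. In type $\mathrm{K3}^{[n]}$, the algebraic part of Markman's Mukai lattice is indefinite of rank $18$, and its discriminant group has at most $6$ generators. It therefore contains $U$ (\cite[Corollary~1.13.5]{Nik}), and the claim is \cite[Proposition~4]{Add}.

In type OG10, the lattice $T(X)$ has rank $6$, so it embeds primitively in the K3 lattice and is Hodge-isometric to $T(S)$ for some $S$. The manifold $X_0=\widetilde M_{(2,0,-2)}(S,H)$ has $T(X_0)\cong T(S)$ by \cite{PR}. The OG10 lattice has discriminant of order $3$, which is prime to that of $T(X)$. Hence the Picard lattices of $X$ and $X_0$ have the same discriminant form (\cite[Proposition~1.15.1]{Nik}). They are indefinite of rank $18$, with at most $6$ generators for the discriminant group. By \cite[Theorem~1.14.2]{Nik} the isometry $T(X)\cong T(X_0)$ extends to a Hodge isometry of the second cohomology lattices. Up to sign it preserves the orientation, so $X$ and $X_0$ are birational by \cite{Ono}.

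Birational symplectic manifolds have isomorphic motives (\cite{Rie}). So the homological motive of $X$ is a summand of a sum of twists of motives of powers of $S$.

An indefinite hermitian form of rank $3$ over $K$ is isotropic. Hence $T\cong(U^{\oplus2}\oplus\langle-m,-m\rangle)_\Q$ for some $m>0$, and Theorem~\ref{thm:Flo}(1) applies to $S$. The standard conjectures hold for surfaces and abelian varieties, so their homological motives generate a semisimple category. Thus the transcendental motive of $S$ is a summand of the motive of the square of its Kuga--Satake variety. The latter is isogenous to a product of copies of $A$ and $E$ (\cite{vG}). Indeed, its first cohomology is built from the four pieces $\bigwedge^jT\otimes\chi^{-1}$ of the spin representation, and up to twist these are $\overline\chi$, $W$, $\overline W$ and $\chi$.

The fourfold $A\times E$, with $\oH^1=(W\oplus\chi)_\Q$, is of Weil type. Rescaling the polarisation of $E$ makes its discriminant equal to $1$. By Theorem~\ref{thm:Flo}(2), all Hodge classes on $X\times Y$ are therefore algebraic. We apply this to $\pr_M$ followed by the inclusion of Lemma~\ref{lem:occurs}, and to a retraction of that inclusion.
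\end{proof}

\section{Ceresa cycles}\label{sec:ceresa}

From now on $\ell=5$. We put $N_\ell=N\otimes\Q_\ell$ and $M_\ell=M_\Q\otimes\Q_\ell$.

\subsection{A cycle on the cube of an elliptic curve}
The next result goes back to Bloch (\cite{Blo}). We include a proof, by reduction modulo a prime, because we need it in this precise form.

\begin{proposition}\label{prop:gamma}
There is a homologically trivial cycle $\gamma\in\CH^2(E^3)$, defined over a number field $k_0$, with the following property. For every finite extension $k$ of $k_0$, the component $[\gamma]\in\oH^1(k,N_\ell(2))$ of its $\ell$-adic Abel--Jacobi class is non-zero.
\end{proposition}

\begin{proof}
Let $C$ be the plane quartic $w^4=x^3-x$, and let $o$ be its point at infinity, so that $4o$ is a canonical divisor. The curve has good reduction at all odd primes. Over $\Qbar$ it is the Fermat quartic, and its jacobian is isogenous to $E^3$. By good reduction, there is a number field $k_0\ni i$, unramified at $5$, over which all automorphisms of $C$ and all homomorphisms from its jacobian to $E$ are defined. Let $\Delta_o$ be the modified diagonal of Gross and Schoen on $C^3$ (\cite{GS}), and let
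\[
\delta\in\oH^1\big(k_0,\oH^3(C^3_{\Qbar},\Z_5(2))\big)
\]
be its Abel--Jacobi class.

We first check that $\delta\neq0$. Reduce modulo a prime above $19$, intersect $\Delta_o$ with the graph of the $19$-power Frobenius on the first two factors, and project to the third factor. The result is the divisor $\sum_{q\in C(\F_{19})}(q-o)$. Its image in $E$ under $(x,w)\mapsto(x,w^2)$ is twice the sum of the points of $E(\F_{19})$ whose ordinate is a non-zero square. These points are
\[
(2,5),\ (5,5),\ (12,5),\ (3,9),\ (6,1),\ (15,4),\ (9,6),\ (11,16).
\]
The first three are collinear. Moreover
\[
(3,9)+(6,1)=(15,4),\qquad 2\cdot(15,4)=(6,18),\qquad (9,6)+(11,16)=(5,14).
\]
So the sum is $(6,18)+(5,14)=(5,5)$. Since $E(\F_{19})\cong\Z/2\times\Z/10$, this point has order divisible by $5$. The Abel--Jacobi map commutes with correspondences and with specialisation, and for divisors it is the Kummer map. Hence $\delta\neq0$.

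Next we show that $\delta$ is not torsion. Let $G\cong\mu_4^3/\mu_4$ be the group of diagonal automorphisms of the Fermat quartic. For $g\in G$ the class $go-o$ is killed by $4$, and so is $\Delta_{go}-\Delta_o$. Therefore $\delta$ lies in the direct summand $\oH^1(k_0,\Lambda)$, where $\Lambda=\oH^3(C^3_{\Qbar},\Z_5(2))^G$.

The characters of $G$ on $\oH^{1,0}(C)$ are $a_1=(2,1,1)$, $a_2=(1,2,1)$ and $a_3=(1,1,2)$. Up to order, the only triples among the $\pm a_j$ with sum zero are $\pm(a_1,a_2,a_3)$. So $\oH^3(C^3)^G$ lies in $\oH^1(C)^{\otimes3}$ and has type $(3,0)+(0,3)$. Pushing forward along products of three maps $C\to E$ thus embeds $\Lambda\otimes\Q$ in a sum of copies of $N_\ell(2)$.

The curve $E$ is ordinary at $5$. An inertia group at $5$ therefore acts on $N_\ell(2)$ by the powers $2$ and $-1$ of the cyclotomic character. Both are non-trivial modulo $5$. Hence $\Lambda/5\Lambda$ has no Galois invariants, and $\oH^1(k_0,\Lambda)$ is torsion-free.

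It follows that one of the push-forwards of $\Delta_o$ to $E^3$ has a non-zero class in $\oH^1(k_0,N_\ell(2))$. We call it $\gamma$. Restriction to a finite extension is injective with $\Q_\ell$-coefficients.
\end{proof}

\subsection{Cycles over a Picard modular surface}
Let $F$ be an algebraic closure of $\Qbar(B)$. A homologically trivial cycle $c\in\CH^2(\sA_F)$ spreads out over a connected surface $B'$ that is \'etale over $B$. Projecting its class by means of (\ref{eq:prim}), we obtain
\[
[c]\in\varinjlim_{B'}\oH^1(B'(\C),P_\C).
\]

The curves with an automorphism that usually describe $B$ are of no use here, because their Ceresa cycle is invariant under that automorphism. We use the other jacobians isogenous to $\sA_F$. The idea of separating their Ceresa cycles by ramification along the hyperelliptic locus is due to Nori (\cite{Nori89}).

\begin{proposition}\label{prop:c}
There are homologically trivial cycles $c_1,c_2,\ldots\in\CH^2(\sA_F)$ whose classes $[c_j]$ are linearly independent over $\C$.
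\end{proposition}

\begin{proof}
For a curve $C$ of genus $3$, let $\iota\colon C\to J(C)$ be the map $x\mapsto4x-K_C$, and put $c=\iota_*[C]-(-1)^*\iota_*[C]$. With level $3$ structures, the Torelli map is a double cover of its open image, branched along the hyperelliptic divisor (\cite{OS}). The covering involution sends $c$ to $-c$.

Fix a symplectic basis of $W_\Q$, so that $\mathbb B$ lies in the Siegel space $\mathfrak H$ of genus $3$. Let $D\subset\mathfrak H$ be the theta-null divisor, whose complement parametrises the jacobians of non-hyperelliptic curves. On $\mathfrak H\setminus D$, the primitive part $\nu$ of the normal function of $c$ is defined up to sign. We view it as a map to the real torus attached to $\oH^3_{\mathrm{prim}}$. Its differential $d\nu$ is a real analytic form with values in $\oH^3_{\mathrm{prim}}\otimes\R$. This form is not identically zero. Otherwise monodromy would force $\nu$ to be torsion, contrary to Ceresa's theorem (\cite{Cer}, see also \cite{Hai}).

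Fix $b_0\in\mathbb B$, and let $\Omega\subset\Sp_6(\R)$ be the set of $g$ with $gb_0\notin D$. It is open, dense and connected. Let $\Omega_0\subset\Omega$ be the closed real analytic subset where
\[
d\nu\big(g\cdot T_{b_0}\mathbb B\big)\subset g\cdot\big((\textstyle\bigwedge^3W)_\Q\otimes\R\big).
\]
We claim that $\Omega_0\neq\Omega$.

Suppose the contrary, and take $x\in\mathfrak H\setminus D$. The tangent space at $x$ is $\Sym^2\oH^{0,1}$, and the stabiliser of $x$ is the unitary group of $\oH^{1,0}$. So for each orthonormal basis $e_1,e_2,e_3$ of $\oH^{1,0}$ there is $g\in\Omega$ such that $gb_0=x$ and $gW_\C=\langle e_1,\bar e_2,\bar e_3\rangle$. The tangent plane to $g\mathbb B$ is then $\langle\bar e_1\bar e_2,\bar e_1\bar e_3\rangle$. Hence $d\nu$ maps the complex line $\C\bar e_1\bar e_2$ into
\[
\langle e_1\wedge\bar e_2\wedge\bar e_3,\ \bar e_1\wedge e_2\wedge e_3\rangle.
\]
Exchanging $e_1$ and $e_2$, we see that it also maps this line into
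\[
\langle e_2\wedge\bar e_1\wedge\bar e_3,\ \bar e_2\wedge e_1\wedge e_3\rangle.
\]
The two planes meet in $0$. As the basis varies, the lines $\C\bar e_1\bar e_2$ span the tangent space. So $d\nu=0$ everywhere, a contradiction. This proves the claim, and $\Omega\setminus\Omega_0$ is open and dense in $\Sp_6(\R)$.

Let $g\in\Sp_6(\Q)$ lie in $\Omega\setminus\Omega_0$. It defines a map from a finite \'etale cover of $B$ to the moduli space of principally polarised abelian threefolds with level $3$ structure, and an isogeny from $\sA$ to the pullback of the universal family. Pulling back $c$ gives a cycle $c_g\in\CH^2(\sA_F)$. Since $g\notin\Omega_0$, the $P_\Q$-component of its normal function is not torsion.

By the Borel density theorem, $P_\Q$ has no invariants on any $B'$. By the theorem of the fixed part, a normal function of geometric origin for $P_\Q$ with zero class in $\oH^1(B'(\C),P_\Q)$ is then torsion. So the class of $c_g$ in this group is non-zero. Its two complex components are conjugate, and hence $[c_g]\neq0$.

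Let $\mathcal G\subset\operatorname{Gal}(F/\Qbar(B))$ be the subgroup fixing the function fields of all finite \'etale covers of $B$. It acts on $c_g$, and so on $[c_g]$, by the character $\varepsilon_g\colon\mathcal G\to\{\pm1\}$ of the pulled back Torelli cover. The branch locus of this cover in $\mathbb B$ is a proper closed analytic subset $R_g$, and it depends only on $\varepsilon_g$.

Suppose that $g_1,\ldots,g_r$ have been chosen, and pick $b\in\mathbb B$ outside $R_{g_1}\cup\dots\cup R_{g_r}$. The tangent planes considered above span the tangent space of $\mathfrak H$. So there is $g\in\Sp_6(\R)$ such that $g\mathbb B$ meets the locus of hyperelliptic jacobians transversally at $gb$. Choose $g_{r+1}\in\Sp_6(\Q)$ in $\Omega\setminus\Omega_0$ and close to $g$. Then $R_{g_{r+1}}$ contains a point close to $b$, so $\varepsilon_{g_{r+1}}$ differs from $\varepsilon_{g_1},\ldots,\varepsilon_{g_r}$. Non-zero eigenvectors for distinct characters are linearly independent, and we take $c_j=c_{g_j}$.
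\end{proof}

\section{When is a product of Ceresa cycles algebraically trivial?}\label{sec:invariant}

Put $\sY=\sA\times E^3$, an abelian scheme over $B$. By a \emph{model} we mean a smooth geometrically connected surface $B'$ over a number field $k\subset\Qbar$, with an \'etale map to $B$ and a compatible embedding $k(B')\subset F$. We always take $k$ large enough for $B$, $\sY$, the polarisation, the endomorphisms and $\gamma$ to be defined over it. The models form a filtered system with limit $\operatorname{Spec}F$.

\subsection{Vanishing on the ball}
Everything in this section rests on the following lemma. We write $\DR$ for the holomorphic de Rham complex of a variation of Hodge structure, with its Hodge filtration $\mathrm F^\bullet$.

\begin{lemma}\label{lem:koszul}
Let $B'$ be a model, and let $\mathbb L$ be the variation formed by the first cohomology of a smooth projective family of curves over $B'$. Then the following hold on $B'(\C)$.
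\begin{enumerate}
\item The local systems $M_\Q$ and $M_\Q\otimes\mathbb L$ have no non-zero global sections.
\item The complexes $\mathrm F^3\DR(M_\C)$ and $\mathrm F^4\DR(M_\C\otimes\mathbb L)$ are exact in degrees $0$ and $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The local system $M_\C$ is the product of $\Sym^2W_\C$ and a local system of rank one. It is irreducible by the Borel density theorem, so it has no sections. The Hodge components of a flat section of $M_\C\otimes\mathbb L$ are flat, by the theorem of the fixed part. A non-zero one would give an injection $M_\C^\vee\to\mathbb L\otimes\C$ respecting the Hodge types up to a shift. This is impossible, since $M$ has three Hodge types and $\mathbb L$ has two. The conjugate summand is treated by conjugation.

(2) Let $\Theta$ be the tangent sheaf. As $B'$ is \'etale over $B$, the Kodaira--Spencer map identifies $\Theta$ with $\operatorname{Hom}(W^{1,0},W^{0,1})$. By (\ref{eq:numbers}) we get $M^{3-j,3+j}\cong M^{3,3}\otimes\Sym^j\Theta$ for $j=0,1,2$. Up to non-zero constants, the Higgs field is the multiplication of the symmetric algebra. After dividing by the line bundle $M^{3,3}$, the complexes $\Gr^q\DR(M_\C)$ with $q\geq3$ are
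\[
\begin{array}{lccccc}
q=3:\quad&\sO&\longrightarrow&\Omega^1\otimes\Theta&\longrightarrow&\Omega^2\otimes\Sym^2\Theta,\\
q=4:&0&\longrightarrow&\Omega^1&\longrightarrow&\Omega^2\otimes\Theta,\\
q=5:&0&\longrightarrow&0&\longrightarrow&\Omega^2,
\end{array}
\]
and zero for $q>5$. On a surface, the map in the second row is an isomorphism. Through it, the first row becomes the exact sequence $0\to\bigwedge^2\Theta\to\Theta\otimes\Theta\to\Sym^2\Theta\to0$ tensored with $\Omega^2$. This proves the first assertion.

The complex $\Gr^q\DR(M_\C\otimes\mathbb L)$ has the subcomplex $\Gr^q\DR(M_\C)\otimes\mathbb L^{0,1}$, with quotient $\Gr^{q-1}\DR(M_\C)\otimes\mathbb L^{1,0}$. For $q\geq4$ both are exact in degrees $0$ and $1$, which proves the second assertion.
\end{proof}

Multiplication by integers splits the Leray spectral sequence of an abelian scheme, in Betti and in $\ell$-adic cohomology, compatibly with base change. In particular $\oH^1(B'(\C),M_\Q)$ is a subspace of $\oH^7(\sY_{B'}(\C),\Q)$. As in \S\ref{ss:picard}, it is cut out by endomorphisms of $\sY$ and by the cup product with the class of a symmetric rigidified relatively ample line bundle on $\sA$.

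We also recall how the Hodge and Leray filtrations interact (see \cite[Chapters~5 and~7]{VoiBook}). If a class on the total space lies in $\mathrm F^q$, then its component in the first cohomology of a variation comes from the hypercohomology group $\mathbb H^1(\mathrm F^q\DR)$ of that variation. This group is zero when $\mathrm F^q\DR$ is exact in degrees $0$ and $1$.

\begin{corollary}\label{cor:HT}
Let $B'$ be a model over $k$. The trivial representation of $\operatorname{Gal}(\Qbar/k)$ is not a subquotient of $\oH^1(B'_{\Qbar},M_\ell(4))$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:koszul}(2), we have $\mathrm F^3\oH^1(B'(\C),M_\C)=0$. So the Hodge types $(a,b)$ of this summand of the mixed Hodge structure $\oH^1(B'(\C),M_\Q)$ satisfy $a\leq2$. Those of the conjugate summand satisfy $b\leq2$. They also satisfy $a+b\geq7$, because $\sY_{B'}$ is smooth, and hence $a\geq5$. Therefore $\Gr^4_{\mathrm F}$ vanishes on both summands.

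We now apply the de Rham comparison theorem to $\oH^7(\sY_{B'})$ at a place of $k$ above $\ell$. It holds for open varieties, and it is compatible with morphisms, cup products and Chern classes (\cite{Bei}). It shows that $\oH^1(B'_{\Qbar},M_\ell(4))$ is a Hodge--Tate representation in which the weight $0$ does not occur.
\end{proof}

\subsection{The invariant}
A cycle $z\in\CH^4(\sY_F)$ spreads out over a model $B'$ and has a class in the continuous \'etale cohomology group $\oH^8(\sY_{B'},\Q_\ell(4))$ (\cite{Jan}). Note that we do not extend scalars to $\Qbar$. We take the component in $\oH^2(B',R^6\pi_*\Q_\ell(4))$, where $\pi\colon\sY_{B'}\to B'$ is the projection, and apply $\pr_M$. This defines a homomorphism
\[
\cl_M\colon\CH^4(\sY_F)\longrightarrow\varinjlim_{B'}\oH^2(B',M_\ell(4)).
\]
The next proof follows Nori's strategy of spreading out an algebraic equivalence (\cite{Nori93}). Lemma~\ref{lem:koszul} plays the role of his connectivity theorem.

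\begin{proposition}\label{prop:alg}
The map $\cl_M$ vanishes on algebraically trivial cycles.
\end{proposition}

\begin{proof}
It is enough to consider a cycle $s_1^*Z-s_0^*Z$ over a model $B'$. Here $f\colon\sC\to B'$ is a smooth projective family of connected curves with two sections $s_0,s_1$, and $Z\in\CH^4(\sY\times_B\sC)$. The construction above, applied over the base $\sC$, gives $u\in\oH^2(\sC,f^*M_\ell(4))$. We have to show that $s_0^*u=s_1^*u$. We show that $u$ is pulled back from $B'$.

Put $\mathbb L=R^1f_*\Q$, and consider the Leray spectral sequence of $f$. By Lemma~\ref{lem:koszul}(1), the term $\oH^0(B',M_\ell(4)\otimes R^2f_*\Q_\ell)$ vanishes. So the only obstruction is a class
\[
u'\in\oH^1(B',M_\ell(4)\otimes\mathbb L_\ell).
\]
By the same lemma and the Hochschild--Serre spectral sequence, this group injects into $\oH^1(B'_{\Qbar},M_\ell(4)\otimes\mathbb L_\ell)$.

Under comparison with Betti cohomology, the image of $u'$ is the component of the class of $Z$ in $\oH^1(B'(\C),M_\Q\otimes\mathbb L)$. The class of $Z$ lies in $\mathrm F^4$. So its component in $\oH^1(B'(\C),M_\C\otimes\mathbb L)$ is zero by Lemma~\ref{lem:koszul}(2). The class is rational, so the conjugate component is zero too. Hence $u'=0$.
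\end{proof}

\begin{proposition}\label{prop:indep}
With $\gamma$ and $c_j$ as in Propositions~\ref{prop:gamma} and~\ref{prop:c}, the classes $\cl_M(c_j\times\gamma)$ are linearly independent.
\end{proposition}

\begin{proof}
Let $z=\sum_{j=1}^ra_j\,c_j\times\gamma$, with $a_j\in\Q$ not all zero. Let $B'/k$ be any model over which $c_1,\ldots,c_r$ are spread out. We show that $\cl_M(z)\neq0$ in $\oH^2(B',M_\ell(4))$.

Since $\oH^0(B'_{\Qbar},M_\ell)=0$, the Hochschild--Serre spectral sequence gives an injection
\[
\oH^1\big(k,\oH^1(B'_{\Qbar},M_\ell(4))\big)\hookrightarrow\oH^2(B',M_\ell(4)).
\]
Let $\kappa_j\in\oH^1(B'_{\Qbar},P_\Q\otimes\Q_\ell(2))$ be the class of $c_j$. It is Galois invariant, so the map
\[
\varphi\colon N_\ell(2)^{\oplus r}\longrightarrow\oH^1(B'_{\Qbar},M_\ell(4)),\qquad (n_j)_j\longmapsto\sum_j\pr_M(\kappa_j\otimes n_j)
\]
is Galois equivariant. Cycle classes and the spectral sequences are compatible with products. Therefore $\cl_M(z)$ is, up to sign, the image under $\oH^1(k,\varphi)$ of
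\[
(a_j[\gamma])_j\in\oH^1(k,N_\ell(2))^{\oplus r}.
\]
This element is non-zero by Proposition~\ref{prop:gamma}.

The map $\varphi$ comes from a rational map in Betti cohomology. The complexification of that map is the direct sum of
\[
\C^r\otimes\overline\chi^{\,3}_\C\longrightarrow\oH^1(B'(\C),P_\C)\otimes\overline\chi^{\,3}_\C,
\]
given by the classes $[c_j]$, and of its conjugate. So $\varphi$ is injective by Proposition~\ref{prop:c}. The kernel of $\oH^1(k,\varphi)$ is then a quotient of $\oH^0(k,\operatorname{coker}\varphi)$, which vanishes by Corollary~\ref{cor:HT}.
\end{proof}

We now have the answer to the question of this section, in a form that can be transported by correspondences.

\begin{theorem}\label{thm:abelian}
Let $T$ be generic of Picard type, and let $Y=A\times E^3$ be the associated complex abelian sixfold. There are homologically trivial cycles $z_1,z_2,\ldots\in\CH^4(Y)$ with the following property. For every $\Phi\in\CH^6(Y\times Y)$ acting on $\oH^6(Y,\Q)$ as $\pr_M$, the cycles $\Phi_*z_j$ are linearly independent in $\Griff^4(Y)$.
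\end{theorem}

\begin{proof}
As $T$ is generic, there is an embedding $F\subset\C$ for which $Y$ is isogenous to $\sY_F\otimes_F\C$. We identify the two varieties and put $z_j=c_j\times\gamma$. Cycles modulo algebraic equivalence do not change under an extension of algebraically closed fields. So we may assume that $\Phi$ is defined over $F$, and we may work over $F$.

Spread out $\Phi$ and $z_j$ over a model. The cycle $z_j$ is a product of two fibrewise homologically trivial cycles, so its class lies in the second step of the Leray filtration of $\pi$. The relative correspondence $\Phi$ preserves this filtration. On the graded piece $\oH^2(B',R^6\pi_*\Q_\ell(4))$ it acts as $\pr_M$. Hence $\cl_M(\Phi_*z_j)=\cl_M(z_j)$, and we conclude by Propositions~\ref{prop:alg} and~\ref{prop:indep}.
\end{proof}

\section{When does a symplectic manifold have a large Griffiths group?}\label{sec:main}

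\begin{theorem}\label{thm:main}
Let $X$ be a projective irreducible holomorphic symplectic manifold such that $T(X)_\Q$ is generic of Picard type.
\begin{enumerate}
\item If $X$ is of type OG10 and the discriminant of $T(X)$ is prime to $3$, then $\Griff^6(X)$ is infinite-dimensional.
\item If $X$ is of type $\mathrm{K3}^{[n]}$ with $n\geq6$, then $\Griff^7(X)$ is infinite-dimensional.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $\alpha$ and $\beta$ as in Proposition~\ref{prop:corr}, and $z_j$ as in Theorem~\ref{thm:abelian}. The cycles $\alpha(z_j)\in\CH^p(X)$ are homologically trivial. Their images under $\beta$ are linearly independent in $\Griff^4(Y)$, by Theorem~\ref{thm:abelian} with $\Phi=\beta\circ\alpha$. Correspondences preserve algebraic equivalence, so the $\alpha(z_j)$ are linearly independent in $\Griff^p(X)$.
\end{proof}

\begin{corollary}\label{cor:dense}
The following subsets are dense for the analytic topology.
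\begin{enumerate}
\item In any moduli space of polarised manifolds of type OG10, the set of $X$ such that $\Griff^6(X)$ is infinite-dimensional.
\item In any moduli space of polarised manifolds of type $\mathrm{K3}^{[n]}$ with $n\geq6$, the set of $X$ such that $\Griff^7(X)$ is infinite-dimensional.
\item In the moduli space of smooth cubic fourfolds, the set of $V$ such that $\Griff^6$ is infinite-dimensional for every LPZ variety $\widetilde M_\lambda(V,\tau)$, for $\operatorname{IJ}(V)$ and for its twisted version $\operatorname{IJ}^t(V)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $L$ be the orthogonal complement of the polarisation in the first two cases, and $\oH^4(V,\Z)_{\mathrm{prim}}$ with the opposite form in the third. In each case $L$ contains $U^{\oplus2}\oplus E_8(-1)$; in the first two this follows from Eichler's criterion. So $L$ contains $T_0=U^{\oplus2}\oplus\langle-2\rangle^{\oplus2}$ as a primitive sublattice. We have
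\[
T_0\otimes\Q\cong\langle1,1\rangle\oplus\langle-1,-1\rangle^{\oplus2},
\]
and we let $i$ act on each of the three planes as a rotation by a right angle. A very general point $x_0$ of the corresponding ball is a period with transcendental lattice $T_0$ that is generic of Picard type.

Let $g\in\SO(L\otimes\Q)$ preserve $L\otimes\Z_3$. The transcendental lattice of $gx_0$ is rationally Hodge-isometric to $T_0$. It is also isometric to $T_0$ over $\Z_3$, so its discriminant is prime to $3$. By weak approximation, these $g$ are dense in $\SO(L\otimes\R)$. Hence the points $gx_0$ are dense in the period domain. The period maps are open, so (1) and (2) follow from Theorem~\ref{thm:main}.

For (3), let $V$ be a cubic fourfold with period $gx_0$. By \cite[Section~2]{GGO}, the second cohomology of $\widetilde M_\lambda(V,\tau)$ is Hodge-isometric to an overlattice of $\lambda^\perp\oplus\Z\sigma$ in which $\lambda^\perp$ is primitive and $\sigma$ is algebraic. Its transcendental lattice is therefore that of $V$, with the opposite form, and Theorem~\ref{thm:main} applies.

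The variety $\operatorname{IJ}^t(V)$ is birational to an LPZ variety (\cite[Theorem~1.3]{LPZ}). Finally, $\oH^{2,2}(V,\Z)$ has discriminant prime to $3$, so it contains a class whose degree is prime to $3$. Thus $V$ lies on a Hassett divisor $\mathcal C_d$ with $d\equiv2\pmod6$, and $\operatorname{IJ}(V)$ is also birational to an LPZ variety (\cite[Section~4]{GGO}). All these varieties have the same transcendental lattice, so Theorem~\ref{thm:main} applies to each of them.
\end{proof}

\begin{example}\label{ex:explicit}
Let $a,b\in\C$ be algebraically independent over $\Q$, and let $S$ be the elliptic K3 surface
\[
y^2=x^3+t^2(t-1)^2(t-a)(t-b)\,x.
\]
It is birational to a quotient by $\mu_4$ of the product of $E$ and the curve $w^4=t^2(t-1)^2(t-a)(t-b)$. The part of the jacobian of this curve on which $\mu_4$ acts faithfully is an abelian threefold of signature $(1,2)$. As $a$ and $b$ vary, these threefolds dominate a Picard modular surface (\cite{DM}). So $T(S)_\Q$ is generic of Picard type, and $S$ has Picard rank $16$.

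The fibration has three fibres of type $\mathrm I_0^*$ and two of type $\mathrm{III}$. The zero section and the components of the fibres span a lattice of rank $16$ whose discriminant is, up to sign, a power of $2$. Hence the discriminant of $T(S)$ is prime to $3$. By Theorem~\ref{thm:main}, the groups
\[
\Griff^6\big(\widetilde M_{(2,0,-2)}(S,H)\big)\qquad\text{and}\qquad\Griff^7\big(S^{[n]}\big),\quad n\geq6,
\]
are infinite-dimensional. The first variety is O'Grady's original example.
\end{example}

\begin{remark}
By (\ref{eq:22}), $M_\Q(-1)$ is a summand of the fourth tensor power of $T(S)_\Q$. The same proof therefore shows that $\Griff^5(S^4)$ is infinite-dimensional for every K3 surface $S$ such that $T(S)_\Q$ is generic of Picard type.
\end{remark}

\end{document}
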